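# The minimax risk of isotonic regression on every partial order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax risk of bounded isotonic regression on every finite partially ordered set, up to universal constants, whenever the range bound is at least the noise level. The answer is a combinatorial packing number, and a polynomial-time estimator attains it. Least squares is within a factor $O(\log n)$ of this risk on every partial order, and that factor is sharp. On the square grid the minimax rate is exactly $n^{-1/2}$, while least squares has rate exactly $n^{-1/2}(\log n)^{3/4}$. On cubic grids of every other dimension least squares is rate optimal.

## 1. Introduction

Let $(P,\preceq)$ be a poset with $n$ elements, for example the reachability order of a directed acyclic graph or any set of design points in $\mathbb R^d$. Let $\mathcal M$ be the cone of nondecreasing functions on $P$, and let $K_V=\{f\in\mathcal M:0\le f\le V\}$. We observe $y=f+\sigma\xi$, where $\xi$ is standard Gaussian in $\mathbb R^P$. The least squares estimator (LSE) is the projection $\Pi_{\mathcal M}y$. Put
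$$R^*=\inf_{\tilde f}\sup_{f\in K_V}\mathbb E\|\tilde f-f\|^2,\qquad R^{\rm LS}=\sup_{f\in K_V}\mathbb E\|\Pi_{\mathcal M}y-f\|^2 .$$
The norm is the unnormalized Euclidean norm, and a *rate* is a risk divided by $n$. The letters $c,C$ denote positive universal constants.

### Previous results

Take $V=\sigma=1$. On a chain the minimax rate is $n^{-2/3}$, and the LSE attains it [Z].

On the grid $[m]^d$ with $d\ge2$, a minimax lower bound $n^{-1/d}$ and an LSE upper bound $n^{-1/d}\log^4n$ are due to Chatterjee, Guntuboyina and Sen [CGS] for $d=2$ and to Han, Wang, Chatterjee and Samworth [HWCS] in general. Pananjady and Samworth [PS] reduced the exponent $4$ to $5/2$. Han [H] improved the logarithmic factors for random designs.

Deng and Zhang [DZ] proved that a block max–min estimator attains $n^{-1/d}$ for $d\ge3$ and $n^{-1/2}\log n$ for $d=2$. This left open the exact rate for $d=2$, and whether the gap for the LSE is "analytical or possibly real". Correspondingly, Gao and Wellner [GW] determined the $L^p$ metric entropy of monotone functions on $[0,1]^d$ in every case except $(d,p)=(2,2)$. They conjectured that their logarithmic factor is unnecessary there too.

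For general graphs, [DZ] give an upper bound without a matching lower bound. Neykov [N1] expresses the minimax risk of any convex set through its local packing entropy, which leaves both the evaluation of that entropy and efficient estimation open. Efficient near-optimal estimators are known for certain symmetric convex bodies [N2]. Wang [W] recently settled the analogous questions for flows on trees, a different constraint. I know of no earlier order-theoretic description of $R^*$ for general posets, even up to logarithmic factors.

### New results

An *arrangement* in $[0,V]$ is a family of disjoint nonempty *blocks* $B\subseteq P$, each with a closed interval $I_B\subseteq[0,V]$ of positive length, such that
$$B\ne B',\quad x\in B,\quad x'\in B',\quad x\preceq x'\quad\Longrightarrow\quad \max I_B\le\min I_{B'}. \tag{1}$$
It is a *schedule* if $|I_B|\ge|B|^{-1/2}$ for every block, so that each block has room to move by its own standard error. Let $N_P(V)$ be the largest number of blocks in a schedule in $[0,V]$.

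**Theorem 1.** For every finite poset and all $V\ge\sigma>0$,
$$c\,\sigma^2N_P(V/\sigma)\le R^*\le C\,\sigma^2N_P(V/\sigma).$$
The upper bound is attained by a randomized estimator computable in time polynomial in $n$.

**Theorem 2.** For every finite poset and all $V\ge\sigma>0$,
$$R^{\rm LS}\le C R^*\log\frac{en}{N_P(V/\sigma)} .$$
There are arbitrarily large point sets in $\mathbb R^2$ for which $R^{\rm LS}\ge cR^*\log n$ at $V=\sigma$.

**Theorem 3.** Let $P=[m]^d$ with $m\ge2$, and let $V=\sigma=1$.

(a) If $d=2$, then $R^*/n\asymp n^{-1/2}$, and the block estimator of [DZ] attains this rate. In contrast, $R^{\rm LS}/n\asymp n^{-1/2}(\log n)^{3/4}$.

(b) If $d\ge3$, then $R^{\rm LS}/n\asymp_d R^*/n\asymp_d n^{-1/d}$.

(c) The coordinatewise nondecreasing functions $[0,1]^2\to[0,1]$ have $L^2$ metric entropy of order $\varepsilon^{-2}$ as $\varepsilon\to0$.

Section 3 also treats an unknown range, and prediction with random design and non-Gaussian noise. The regime $V\ll\sigma$ is not covered. Running time counts exact real operations, including square roots and Gaussian draws, and the polynomial is large.

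The number $N_P$ is often easy to compute. For $V\ge1$ it is at least the size of a largest antichain. In the other direction, every schedule and every chain $\Gamma$ satisfy
$$\sum_{B:\,B\cap\Gamma\ne\emptyset}|B|^{-1/2}\le V. \tag{2}$$
For example, a block in $[m]^2$ meets at least $2|B|^{1/2}$ rows and columns in total. Summing (2) over all $2m$ rows and columns gives $N_{[m]^2}(V)\le mV$. Hence
$$N_{[m]^2}(1)=m. \tag{3}$$

**Method.** Every monotone function defines a path metric on $P$, and in every such metric $P$ can be clustered into $O(N_P)$ parts at cost $O(N_P)$. We turn these clusterings into a linear map of trace $O(N_P)$ that improves any given pilot estimate, and then iterate. Iterated localization by linear maps also underlies [N2]. The lower bound extends the hypercube constructions of [HWCS, DZ].

By scaling we take $\sigma=1$ and $V\ge1$ from now on. We write $N=N(V)=N_P(V)$.

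## 2. Schedules and clusterings

### The lower bound in Theorem 1

Take a schedule with $N$ blocks. Replace each block by its hull $\{x:b\preceq x\preceq b'\text{ for some }b,b'\in B\}$. Condition (1) persists by transitivity. The hulls are disjoint, since a common point would put each of two intervals before the other.

For $\theta\in\prod_BI_B$, let $f_\theta=\theta_B$ on $B$. At a point $x$ outside all blocks, let $f_\theta(x)$ be the largest $\max I_B$ among blocks having an element below $x$, or $0$ if there is none.

Then $f_\theta\in K_V$. The only case needing comment is $x\preceq x'\in B'$ with $x$ outside all blocks. A block with an element below $x$ cannot be $B'$, which equals its hull. So (1) gives $f_\theta(x)\le\min I_{B'}$.

Outside the blocks, $f_\theta$ does not depend on $\theta$. This submodel therefore consists of $N$ independent unit-variance normal means $|B|^{1/2}\theta_B$, each ranging over an interval of length at least one. A product of two-point priors gives $R^*\ge cN$. ∎

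### Two lemmas on schedules

**Lemma 4.** For every positive integer $k$, $N(kV)\le2kN(V)$.

*Proof.* Take a schedule in $[0,kV]$. At most $N(V)$ intervals lie in each window $[jV,(j+1)V]$. Every other interval has some $jV$, $0<j<k$, in its interior. Blocks whose intervals share an interior point are mutually incomparable, so they form a schedule with the common interval $[0,1]$. There are thus at most $N(V)$ of them for each $j$. ∎

**Lemma 5 (stretching).** Every arrangement in $[0,V]$ satisfies
$$\sum_B\min\{1,\,|I_B||B|^{1/2}\}^{3/2}\le40N(V).$$

*Proof.* Shrink the intervals so that $\eta_B=|I_B||B|^{1/2}\le1$. Let $\varphi(t)=7\lfloor t\rfloor+6\{t\}^{1/3}$, where $\{t\}$ is the fractional part. This function is strictly increasing, jumps by $1$ at the integers, and has derivative $2\{t\}^{-2/3}$ elsewhere.

Take $\theta$ uniform on $[0,1)$ and apply $t\mapsto\varphi(t+\theta)$ to all endpoints. This gives an arrangement in $[0,20V]$. We claim that the new interval of $B$ has length at least $|B|^{-1/2}$ with probability at least $\eta_B^{3/2}$.

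Write $I_B=[a,a+h]$, so that $h\le1$, and let $\eta=\eta_B$. The variable $\tau=\{a+\theta\}$ is uniform. If $\tau+h\ge1$, the new interval includes a jump and has length at least $1$. This has probability $h$, which proves the claim when $h\ge\eta^{3/2}$.

If $h<\eta^{3/2}$, consider the event $\tau\le\eta^{3/2}$. On it, either the new interval includes a jump or its length is at least
$$2h(2\eta^{3/2})^{-2/3}\ge h/\eta=|B|^{-1/2}.$$
This proves the claim.

The blocks whose new intervals are long enough form a schedule. Taking expectations gives $\sum_B\eta_B^{3/2}\le N(20V)$, and Lemma 4 finishes the proof. ∎

### The clustering theorem

For $F\in K_V$, join each pair $v\preceq v'$ by an undirected edge of length $F(v')-F(v)$. Let $d_F$ be the shortest-path pseudometric, which may take the value $\infty$. Note that $|F(x)-F(x')|\le d_F(x,x')$.

**Proposition 6.** For every $F\in K_V$ one can compute in polynomial time a map $z:P\to P$ with
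$$|z(P)|\le CN,\qquad\sum_{x}d_F(x,z(x))^2\le CN .$$

*Proof.* Write $d=d_F$, and let $B(x,r)$ be the open ball.

*Step 1: separated balls form arrangements.* Suppose that centers $z_i$ and radii $0<t_i\le2$ satisfy $d(z_i,z_j)\ge3(t_i+t_j)$ for $i\ne j$. Give the block $B(z_i,t_i)$ the interval $[F(z_i)-t_i,F(z_i)+t_i]$. If $v\in B(z_i,t_i)$, $v'\in B(z_j,t_j)$ and $v\preceq v'$ with $i\ne j$, then
$$F(v')-F(v)\ge d(v,v')\ge2(t_i+t_j).$$
Hence $F(z_j)-F(z_i)\ge t_i+t_j$, which is (1). All intervals lie in $[-2,V+2]$. After a translation, Lemmas 4 and 5 give
$$\sum_i\min\{1,\,t_i|B(z_i,t_i)|^{1/2}\}^{3/2}\le CN. \tag{4}$$

*Step 2: a small net.* Define
$$\rho(x)=\max\{r>0:r^2|B(x,r)|\le1\}\in(0,1].$$
The maximum exists because $|B(x,r)|$ is a left-continuous step function of $r$. The inclusion $B(x',\rho(x)-d(x,x'))\subseteq B(x,\rho(x))$ shows that $\rho$ is 1-Lipschitz.

Scan $P$ in increasing order of $\rho$. Keep $x$ if its distance to every previously kept point is at least $12\rho(x)$. The kept points satisfy the hypothesis of Step 1 with $t_i=2\rho(z_i)$, and each contributes $1$ to (4). So there are at most $CN$ of them.

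Let $z(x)$ be a nearest kept point. Then $d(x,z(x))\le12\rho(x)$, and it remains to show that $\sum_x\rho(x)^2\le CN$.

*Step 3: a scale of moderate growth.* Let $r(x)$ maximize $r^6/|B(x,r)|$ over $0<r\le\rho(x)$. Compare $r=r(x)$ with $r/6$ and with $\rho=\rho(x)$. Since $\rho^8\le\rho^6/|B(x,\rho)|$, we get
$$|B(x,r)|\le6^6|B(x,r/6)|,\qquad \rho^2\le r^{3/2}|B(x,r)|^{-1/4}. \tag{5}$$

Now scan $P$ in decreasing order of $r(x)$. Select $x$ if it lies in no ball $B(x_i,r_i)$, where the $x_i$ are the previously selected points and $r_i=r(x_i)$. The selected balls cover $P$, and $\rho\le2\rho(x_i)$ on $B(x_i,r_i)$. Also $d(x_i,x_j)\ge\max(r_i,r_j)$, so Step 1 applies with $t_i=r_i/6$. By (5),
$$\sum_x\rho(x)^2\le4\sum_i\rho(x_i)^2|B(x_i,r_i)|\le4\sum_i\big(r_i|B(x_i,r_i)|^{1/2}\big)^{3/2}\le C\sum_i\big(t_i|B(x_i,t_i)|^{1/2}\big)^{3/2}.$$
Each term of the last sum is at most $1$, because $t_i\le\rho(x_i)$. So (4) bounds the sum by $CN$. ∎

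## 3. The estimator

Call a function $\Phi$ on $K_V$ *separable* if $\Phi(h)=\sum_x\phi_x(h(x))$.

**Proposition 7.** Let $g\in K_V$, and let $f$ be a random element of $K_V$. There are an orthogonal projection $\Pi$ of rank at most $CN$ and a separable $\Phi$, with $|\phi_x|\le Cn^2V^2$ on $[0,V]$, such that
$$\|h-\Pi h\|^2\le\Phi(h)\quad\text{for all }h\in K_V,\qquad \mathbb E\Phi(f)\le\tfrac18\mathbb E\|f-g\|^2+CN .$$
Both are computable in polynomial time from $g$ and the numbers
$$a(x)=\big(\mathbb E(f(x)-g(x))_+^2\big)^{1/2},\qquad b(x)=\big(\mathbb E(g(x)-f(x))_+^2\big)^{1/2}.$$

*Proof.* Let $v\preceq v'$ and $\Delta=g(v')-g(v)$. Monotonicity of $f$ and Minkowski's inequality give $a(v)\le a(v')+\Delta$ and $b(v')\le b(v)+\Delta$. Also $a\le V-g$ and $b\le g$. Thus $g+a$ and $g-b$ belong to $K_V$, and
$$F=g+(g+a)+(g-b)\in K_{3V}.$$
Put $D=F(v')-F(v)$ and $s=a+b$. The three summands of $F$ have nonnegative increments adding up to $D$. Hence each of $g,a,b,s$ changes by at most $D$ along the edge, so all four are 1-Lipschitz for $d_F$.

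Apply Proposition 6 to $F$, using $N(3V)\le6N$. Let $\Pi$ average over the fibers of $z$. Let $d_x=d_F(x,z(x))$, and fix a simple shortest path $\gamma_x$ from $x$ to $z(x)$.

We use the signed square $\psi(t)=t|t|$ (the Mazur map), which satisfies $(t-t')^2\le2|\psi(t)-\psi(t')|$. For $h\in K_V$ put $u=h-g$. On the edge above, $u(v')\ge u(v)-\Delta$, so
$$\psi(u(v))-\psi(u(v'))\le2\Delta(|u(v)|+\Delta).$$
Consequently
$$|\psi(u(v'))-\psi(u(v))|\le e_{vv'}(h):=\psi(u(v'))-\psi(u(v))+4\Delta(|u(v)|+\Delta).$$
The right side is separable. Writing every edge with its lower endpoint first, define
$$\Phi(h)=\sum_x\Big(2d_x^2+4\sum_{vv'\in\gamma_x}e_{vv'}(h)\Big).$$
The $x$th summand is at least $(h(x)-h(z(x)))^2$. Therefore $\Phi(h)\ge\|h-h\circ z\|^2\ge\|h-\Pi h\|^2$. There are at most $n^2$ edge terms, which gives the bound on the $\phi_x$.

For $h=f$ we have $\mathbb E\psi(u)=a^2-b^2$ and $\mathbb E|u|\le s$. On $\gamma_x$ we have $s\le s(x)+d_x$ and $D\le d_x$. Hence
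$$\mathbb Ee_{vv'}(f)\le D(s(v)+s(v'))+4D(s(v)+D)\le D(6s(x)+10d_x).$$
The lengths $D$ along $\gamma_x$ add up to $d_x$, so
$$\mathbb E\Phi(f)\le\sum_x\big(24d_xs(x)+42d_x^2\big)\le\tfrac1{16}\sum_xs(x)^2+C\sum_xd_x^2 .$$
Finally, $s(x)^2\le2\mathbb E(f(x)-g(x))^2$ and $\sum_xd_x^2\le CN$. ∎

Next we pass from a random signal to all signals at once. Separability lets us do this efficiently, by online gradient ascent [Zi].

**Proposition 8.** Given $g\in K_V$, one can compute in time polynomial in $n$ and $V$ a symmetric matrix $A_g$ with $\operatorname{tr}(A_g^2)\le CN$ and
$$\|f-A_gf\|^2\le\tfrac14\|f-g\|^2+CN\qquad\text{for all }f\in K_V.$$

*Proof.* Let $m=\lceil V\sqrt n\rceil$. Let $\mathcal O$ be the polytope of arrays $p\in[0,1]^{P\times[m]}$ that are nondecreasing in $x\in P$ and nonincreasing in $k\in[m]$. With $\theta$ uniform on $(0,1)$, define
$$f_p(x)=\frac Vm\,\#\{k:p(x,k)\ge\theta\}.$$
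This is a random element of $K_V$ with $\mathbb P(f_p(x)\ge kV/m)=p(x,k)$. So the expectation of any separable function of $f_p$ is affine in $p$. Every $h\in K_V$ with values in $(V/m)\mathbb Z$ equals $f_p$ for some $0/1$ array $p\in\mathcal O$.

Start from $p_1=0$. At step $t$, apply Proposition 7 to $f_{p_t}$ to obtain $\Pi_t$ and $\Phi_t$. The function
$$J_t(p)=\mathbb E\big[\Phi_t(f_p)-\tfrac18\|f_p-g\|^2\big]$$
is affine, satisfies $J_t(p_t)\le CN$, and has gradient of norm at most $G=Cn^2V^2\sqrt{nm}$. Let $p_{t+1}$ be the projection of $p_t+G^{-2}\nabla J_t$ onto $\mathcal O$. For every $p\in\mathcal O$,
$$\|p_{t+1}-p\|^2\le\|p_t-p\|^2-2G^{-2}\big(J_t(p)-J_t(p_t)\big)+G^{-2}.$$
Summing over $T=\lceil nmG^2\rceil$ steps gives $T^{-1}\sum_tJ_t(p)\le CN+1$.

Set $A_g=T^{-1}\sum_t\Pi_t$. Its eigenvalues lie in $[0,1]$, and its trace is at most $CN$. By convexity, every $h\in K_V$ with values in $(V/m)\mathbb Z$ satisfies
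$$\|h-A_gh\|^2\le\tfrac18\|h-g\|^2+CN.$$
Rounding any $f\in K_V$ down gives such an $h$ with $\|f-h\|\le1$. Thus $\|f-A_gf\|\le8^{-1/2}\|f-g\|+C\sqrt N$, and squaring proves the claim.

Projections onto $\mathcal O$ and $K_V$ are ordinary isotonic regressions followed by clipping (see Section 4). These can be computed exactly in polynomial time by minimum cuts [SWW]. ∎

### The upper bound in Theorem 1

If $V\ge n$, all singletons can be scheduled, so $N=n$ and the estimator $y$ suffices. Otherwise let $L$ be the least positive integer with $4^L\ge nV^2$.

From $y$ generate *independent* vectors $y_1,\dots,y_L$, where $y_k$ is Gaussian with mean $f$ and covariance $2^kI$. To do so, add to $L$ copies of each coordinate $y(x)$ an independent centered Gaussian vector with covariance $\operatorname{diag}(2,4,\dots,2^L)-\mathbf 1\mathbf 1^\top$. This matrix is positive semidefinite by Cauchy–Schwarz, since $\sum_k2^{-k}\le1$.

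Put $g_{L+1}=0$ and
$$g_k=\Pi_{K_V}\big(A_{g_{k+1}}y_k\big),\qquad k=L,\dots,1 .$$
The vector $y_k$ is independent of $g_{k+1}$. By Proposition 8, the risks $E_k=\mathbb E\|g_k-f\|^2$ satisfy
$$E_k\le\tfrac14E_{k+1}+C2^kN. \tag{6}$$
Therefore $E_1\le4^{-L}nV^2+CN\sum_k2^k4^{1-k}\le CN$. The estimator is $g_1$. ∎

### Two extensions

**Unknown range.** *There is a polynomial-time estimator, not using $V$, whose risk is at most $CN(\max\{1,\max f-\min f\})$ for every $f\in\mathcal M$.*

*Proof.* Split $y$ into independent vectors $y',y''$ with mean $f$ and covariance $2I$. As candidates take $y'$ itself and the estimators computed from $y'$ for all ranges $[a,b]$, where $b-a\ge2$ and $a,b$ are integers within $n+4$ of the average of $y'$. Output the candidate nearest to $y''$.

By the Gaussian maximal inequality, the risk is at most $C$ times the expected loss of the best candidate, plus $C\log(2n)$. The last term is harmless because $N(1)\ge\lfloor n^{1/3}\rfloor$, as one sees by cutting a linear extension into equal blocks.

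If $\max f-\min f\ge n$, the candidate $y'$ suffices. Otherwise the range $[\lfloor\min f\rfloor-1,\lceil\max f\rceil+1]$ suffices, by Lemma 4. It is available except on an event of probability at most $2e^{-n}$, on which $y'$ contributes $O(1)$. ∎

**Prediction.** *Let $(X_i,Y_i)$ be i.i.d., with $X_i$ in any measurably ordered space. Suppose that $f(X)=\mathbb E[Y\mid X]$ is nondecreasing with values in $[0,1]$, and that $\mathbb E[Y^2\mid X]\le\tau^2$ with $\tau\ge1$. Then a polynomial-time randomized predictor trained on $n$ pairs satisfies*
$$\mathbb E\big(\tilde f(X_{n+1})-f(X_{n+1})\big)^2\le C\tau^2\,\mathbb EN_{\{X_1,\dots,X_{n+1}\}}(1)/n .$$

*Proof.* Lemmas 4–5 and Propositions 6–8 do not use antisymmetry, so repeated design points are allowed. Randomly relabel the $n+1$ indices and run the iteration with $V=1$, modified as follows.

In round $k$, work on the indices not yet used. Use each of them independently with probability $2^{-k-1}$. Set $y_k(i)=2^{k+1}Y_i$ on the indices used in this round, and $y_k(i)=0$ on the others. Given the design and the past, these coordinates are independent and unbiased, with variance at most $2^{k+1}\tau^2$. Since $N$ cannot increase on passing to a subset, (6) holds for the error on the unused indices, with $C\tau^2$ in place of $C$.

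Each index stays unused with probability at least $1/2$. Run the procedure conditionally on the query index staying unused, so that its label is never needed. Exchangeability gives the bound. ∎

## 4. Least squares loses at most a logarithm

Write $\hat f=\Pi_{\mathcal M}y$. An *upper set* is a set whose indicator is nondecreasing, and a *lower set* is the complement of one. Optimality of $\hat f$ gives $\sum_U(y-\hat f)\le0$ for every upper set $U$, with equality for $U=\{\hat f>t\}$. Hence
$$\sum_x(\hat f(x)-t)_+=\max_{U\text{ upper}}\sum_{x\in U}(y(x)-t), \tag{7}$$
and $\{\hat f>t\}$ attains the maximum.

For $h\in K_V$ we have $\langle y,h\rangle-\frac12\|h\|^2=\int_0^V\sum_{\{h>t\}}(y-t)\,dt$. So $\bar f=\Pi_{K_V}y$ is $\hat f$ clipped to $[0,V]$.

By the max–min formula [RWD], $\Pi_{\mathcal M}$ preserves the pointwise order. For $f\in K_V$ this gives $\Pi_{\mathcal M}\xi\le\hat f\le\Pi_{\mathcal M}\xi+V$, and hence $|\hat f-\bar f|\le|\Pi_{\mathcal M}\xi|$. With $\delta(P)=\mathbb E\|\Pi_{\mathcal M}\xi\|^2$, we obtain
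$$\mathbb E\|\hat f-f\|^2\le2\mathbb E\|\bar f-f\|^2+2\delta(P). \tag{8}$$

The statistical dimension $\delta$ increases with the cone and is additive over products. It is therefore subadditive over partitions of $P$. On a chain of length $\ell$ it is at most $\log(e\ell)$ [ALMT]. By Dilworth's theorem, $P$ splits into at most $N$ chains, so
$$\delta(P)\le N\log(en/N). \tag{9}$$

**Lemma 9.** An $\varepsilon$-separated subset of $K_V$ lying within $4\varepsilon$ of some $g\in K_V$ has log-cardinality at most $C(N+N^2/\varepsilon^2)$.

*Proof.* By Theorem 1 and Lemma 4, at any noise level $\sigma\le1$ some estimator has risk at most $C_1\sigma N$ on $K_V$.

If $\varepsilon^2\le16C_1N$, take $\sigma=\varepsilon^2/(16C_1N)$. By Markov's inequality, that estimator identifies each member of the separated set with probability at least $3/4$. Fano's inequality bounds the log-cardinality by $C(1+\varepsilon^2/\sigma^2)\le C(1+N^2/\varepsilon^2)$.

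For larger $\varepsilon$, contract the set towards $g$ until $\varepsilon^2=16C_1N$. ∎

*Proof of the upper bound in Theorem 2.* Let $S_t=\{h\in K_V:\|h-f\|\le t\}$, where $t\ge\sqrt N$. Applying Lemma 9 at successively halved radii shows that the $\varepsilon$-entropy of $S_t$ is at most $C(N\log(2t/\varepsilon)+N^2/\varepsilon^2)$ for $\varepsilon\le t$. Dudley's bound, truncated at $\varepsilon_0=N/\sqrt n$, gives
$$\mathbb E\sup_{h\in S_t}\langle\xi,h-f\rangle\le C\Big(\varepsilon_0\sqrt n+t\sqrt N+N\log\frac t{\varepsilon_0}\Big)\le C\Big(t\sqrt N+N\log\frac{en}N\Big).$$
This is at most $t^2/2$ when $t^2$ is a large constant multiple of $N\log(en/N)$. By [C, Corollary 1.2 and Proposition 1.3], every $t\ge1$ with that property satisfies $\mathbb E\|\bar f-f\|^2\le Ct^2$. Combine this with (8), (9) and Theorem 1. ∎

## 5. The bias of least squares

Write $\xi(A)=\sum_{x\in A}\xi(x)$. For a poset $Q$, let
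$$w(Q)=\mathbb E\max_{U\text{ upper in }Q}\xi(U).$$
Lower sets give the same value. The functional $w$ is subadditive over partitions and cannot increase on passing to a subposet. Also $w(Q)\ge\mathbb E\xi(Q)_+=\sqrt{|Q|/2\pi}$, and $w(Q)\le2\sqrt{|Q|}$ for chains by Doob's inequality. The maximum is a $\sqrt{|Q|}$-Lipschitz function of $\xi$, so its variance is at most $|Q|$.

The next lemma shows that the LSE spreads out the steps of a suitable staircase signal.

**Lemma 10.** There is a universal $C_0$ with the following property. Suppose that $P$ is partitioned into $J$ cells, and that $q,s,w_0,\gamma>0$ satisfy these conditions.

1. Each cell has a rank in $\{0,\dots,k-1\}$. If $x\preceq x'$ lie in different cells, then $x'$ has strictly larger rank.
2. The cells are grouped into $S$ *strings*. Of any two cells in a string, one lies entirely below the other.
3. Every cell $Q$ satisfies $q\le|Q|\le4q$ and $w_0\le w(Q)\le sq/2$.
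4. Every cell $Q$ satisfies $\mathbb E\max_A[\xi(A)-s|A|]\le\gamma$, both over its upper sets and over its lower sets.
5. $2sk\le1$ and $4kS(\gamma+C_0\sqrt q)\le Jw_0$.

Then $R^{\rm LS}\ge Jw_0^2/(16q)$ at $V=\sigma=1$.

*Proof.* Let $f=2s\cdot\text{rank}\in K_1$, and put $G(t)=\sum_x[(\hat f(x)-t)_+-(f(x)-t)_+]$. The function
$$u\mapsto\sum_{j=0}^{k-1}\big[(u-2sj)_+-(u-2sj-s)_+\big]$$
is 1-Lipschitz. Therefore
$$\|\hat f-f\|_1\ge\sum_{j=0}^{k-1}\big[G(2sj)-G(2sj+s)\big]. \tag{10}$$

In (7) with $t=2sj$, take $U$ to consist of all cells of rank above $j$, together with the $\xi$-maximizing upper set of each cell of rank $j$. This gives $\sum_j\mathbb EG(2sj)\ge Jw_0$.

Now let $t=2sj+s$ and $U_0=\{f>t\}$. Since $|f-t|\ge s$, (7) gives
$$G(t)\le\xi(U_0)+\max_U\big[\xi(U\setminus U_0)-s|U\setminus U_0|\big]+\max_U\big[-\xi(U_0\setminus U)-s|U_0\setminus U|\big].$$
We bound the first maximum one string at a time. The second is symmetric.

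List the cells of a string outside $U_0$ from the top down, as $Q_1,Q_2,\dots$. The trace of $U$ on them is $Q_1\cup\dots\cup Q_i\cup A$ for some $i\ge0$ and some upper set $A$ of $Q_{i+1}$. The expected contribution of the string is thus at most
$$\gamma+\sum_{i\ge1}\mathbb E(X_i-siq)_+,\qquad X_i=\xi(Q_1\cup\dots\cup Q_i)+\max_A\xi(A).$$
Here $X_i$ is $\sqrt{8qi}$-Lipschitz in $\xi$. By condition 3,
$$siq-\mathbb EX_i\ge siq/2\ge i\sqrt{q/2\pi}.$$
Gaussian concentration bounds the $i$th term by $C\sqrt{qi}\,e^{-ci}$, so the sum is at most $C_0\sqrt q$.

Hence $\mathbb EG(2sj+s)\le2S(\gamma+C_0\sqrt q)$. By (10) and condition 5, $\mathbb E\|\hat f-f\|_1\ge Jw_0/2$. Since $n\le4qJ$, Cauchy–Schwarz finishes the proof. ∎

### Sharpness in Theorem 2

Write $Q\oplus Q'$ for $Q$ placed entirely below $Q'$, and $Q\sqcup Q'$ for the incomparable union. Let $D_0$ be a point, and let
$$D_{j+1}=(D_j\oplus D_j)\sqcup(D_j\oplus D_j).$$
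This is the poset analogue of the diamond graph. It is a union of $2^j$ chains of length $2^j$, so $w(D_j)\le2\cdot2^{3j/2}$. We need two more facts.

**Fact 1.** $w(D_j)\ge cj2^j$.

On a copy of $D_j$, let $X=\max_U\xi(U)$ and $Y=X-\xi(D_j)$. Both have mean $w=w(D_j)$. On $D_j\oplus D_j$ the maximum equals $\xi(\text{top copy})+\max(Y_{\rm top},X_{\rm bottom})$. By independence and Jensen's inequality,
$$\mathbb E|Y_{\rm top}-X_{\rm bottom}|\ge\max\{\mathbb E|X-w|,\mathbb E|Y-w|\}\ge\tfrac12\mathbb E|\xi(D_j)|.$$
So $w(D_{j+1})\ge2w(D_j)+c2^j$, and the fact follows.

**Fact 2.** There is a random chain in $D_j$ whose probability $p(B)$ of meeting any given set $B$ satisfies $|B|\le8\cdot4^jp(B)^2$.

This is clear for $j=0$. In $D_{j+1}$, choose one of the two components uniformly and concatenate independent random chains in its two copies of $D_j$.

Given the component, the hitting probability is $p=p_1+p_2-p_1p_2$. If $p\ge1/2$, then $B$ has at most $2\cdot4^j\le8\cdot4^jp^2$ points in that component. If $p<1/2$, then $p_1+p_2\le1$, so $p^2\ge p_1^2+p_2^2$, and induction gives the same bound. Adding the two components gives
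$$|B|\le8\cdot4^j(p^2+p'^2)\le8\cdot4^{j+1}\big((p+p')/2\big)^2 .$$

**The construction.** Let $j$ be large. Put $q=4^j$, $w_0=w(D_j)$, $s=4w_0/q$ and $k=\lfloor1/(2s)\rfloor$. Then $k\asymp q/w_0$ and $k\le\sqrt q$. Let $\Gamma$ be a chain of length $q$, let $Q=\Gamma\oplus D_j\oplus\Gamma$, and let $P=Q\oplus\dots\oplus Q$ with $k$ copies. Then $n\le3q^{3/2}$. This poset embeds in $\mathbb R^2$: realize $\oplus$ along the diagonal and $\sqcup$ along the antidiagonal.

Apply Lemma 10 with the copies of $Q$ as cells, so that $J=k$ and $S=1$. We have $w_0\le w(Q)\le w_0+4\sqrt q\le2w_0$. An upper or lower set of $Q$ that meets $D_j$ contains a whole copy of $\Gamma$, and so pays a penalty of at least $sq\ge w_0$. By the bound for chains and the variance bound, condition 4 holds with $\gamma=5\sqrt q$. Condition 5 holds for large $j$ by Fact 1. Therefore
$$R^{\rm LS}\ge kw_0^2/(16q)\ge cw_0\ge c\sqrt q\log n .$$

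It remains to show that $N_P(1)\le C\sqrt q$. The poset $P$ is an ordinal sum of $3k$ pieces, and the blocks of a schedule are of three kinds.

- *Blocks meeting several pieces.* By (1), no two blocks straddle the same cut between consecutive pieces. There are at most $3k$ such blocks.
- *Blocks inside copies of $D_j$.* Concatenate the random chains of Fact 2 and take expectations in (2). There are at most $\sqrt{8q}$ such blocks.
- *Blocks inside copies of $\Gamma$.* These lie in a single chain. By Hölder's inequality and (2), their number is at most $(\sum|B|^{-1/2})^{2/3}(\sum|B|)^{1/3}\le(2kq)^{1/3}$.

Theorem 1 now gives $R^*\le C\sqrt q$. ∎

## 6. Grids

We use two published results from the theory of random matchings.

**(T)** [T, Chapter 4; a consequence of the ellipsoid theorem.] The piecewise linear 1-Lipschitz functions on $[0,1]$ that vanish at both endpoints admit nested partitions $\mathcal A_j$, with $|\mathcal A_0|=1$ and $|\mathcal A_j|\le2^{2^j}$, such that $\sum_j4^j\Delta_j(\phi)^2\le C$ for every $\phi$. Here $\Delta_j(\phi)$ is the $L^2$ diameter of the part of $\mathcal A_j$ containing $\phi$.

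**(S)** [S] For $\nu$ independent uniform points $X_i\in[0,1]^2$ and independent uniform signs $\epsilon_i$,
$$\mathbb E\max_{U\text{ upper}}\sum_i\epsilon_i1_U(X_i)\ge c\sqrt\nu\log^{3/4}\nu.$$
This is Shor's lower bound for up-right matching, restated using Hall's theorem.

**Lemma 11.**

(i) $w([a]\times[b])\le C\sqrt{ab}\log^{3/4}(a+b)$.

(ii) $w([\ell]^2)\ge c\ell\log^{3/4}\ell$ for large $\ell$.

(iii) $w([m]^d)\le C_dm^{d-1}$ for $d\ge3$.

Part (i) is a Gaussian form of the Leighton–Shor bound, proved as in [T]. Part (iii) is a fixed-design version of a bound in [H].

*Proof.* (i) Rescale the rectangle to the unit square and rotate it by $45^\circ$. After a constant rescaling, the boundary of an upper set $U$ is the graph of a function $\phi_U$ as in (T), and
$$|U\triangle U'|\le Cab\|\phi_U-\phi_{U'}\|_2.$$
There are at most $2^{a+b}$ upper sets, so the partitions can be replaced by singletons from level $j_0=\lceil\log_2(a+b)\rceil$ on. The generic chaining bound and Hölder's inequality give
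$$w\le C\sqrt{ab}\,\sup_\phi\sum_{j<j_0}2^{j/2}\Delta_j(\phi)^{1/2}\le C\sqrt{ab}\,j_0^{3/4}.$$

(ii) Apply (S) with $\nu=\lceil\ell^2\log\ell\rceil$. Divide the square into $\ell^2$ equal cells. The largest number $M$ of points in a cell satisfies $\mathbb EM\le C\log\ell$.

The cells contained in an upper set $U$ form an upper set of $[\ell]^2$. At most one cell on each diagonal is partly covered by $U$, so those cells contribute at most $2\ell M$. Condition on the points, replace the signs by Gaussians, and apply the contraction principle to the cell sums. This gives
$$c\ell\log^{5/4}\ell\le\sqrt{\pi/2}\;\mathbb E\sqrt M\;w([\ell]^2)+2\ell\,\mathbb EM,$$
which implies (ii).

(iii) We may assume that $m$ is a power of two. Let $U_j$ be the union of the dyadic cubes of side $2^j$ contained in $U$. Counting two-dimensional slices shows that $U_j$ takes at most $4^{(m/2^j)^{d-1}}$ values. It determines $U_{j+1}$. At most one cube on each diagonal is partly covered, so $|U_j\setminus U_{j+1}|\le2d\,m^{d-1}2^j$. Summing the Gaussian maximal inequality over $j$ gives
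$$w\le C_dm^{d-1}\sum_{j\ge0}2^{-j(d-2)/2}\le C_dm^{d-1}.\qquad∎$$

### Proof of Theorem 3

**Minimax rates.** For $d=2$, use (3) and Theorem 1. For every $d$, some level set of the coordinate sum is an antichain of size at least $m^{d-1}/d$. So $R^*\ge cm^{d-1}/d$.

**Upper bounds for the LSE.** The projection inequality gives $\|\bar f-f\|^2\le\langle\xi,\bar f-f\rangle$. Since $K_1$ is the convex hull of the indicators of upper sets, $\mathbb E\|\bar f-f\|^2\le w(P)$.

By [CGS, Theorem 2.1], $\delta([m]^2)\le C\log^8m$. Slicing gives $\delta([m]^d)\le Cm^{d-2}\log^8m$. Now (8) and Lemma 11 prove the upper bounds in (a) and (b). This completes (b).

**Lower bound for the LSE when $d=2$.** We may assume that $m$ is large. For an integer $\ell$ chosen below, split $[m]$ into $k_0=\lfloor m/\ell\rfloor$ intervals with lengths in $[\ell,2\ell]$.

Apply Lemma 10 to the product cells. Cell $(i,j)$ has rank $i+j-2$, and the strings are the diagonals on which $i-j$ is constant. Thus $q=\ell^2$, $J=k_0^2$ and $k=S=2k_0-1$, so $kS\le4J$.

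Put $\Lambda=\ell\log^{3/4}\ell$. By Lemma 11, every cell satisfies $c_2\Lambda\le w(Q)\le C_2\Lambda$. Set $w_0=c_2\Lambda$ and $s=2C_2\Lambda/(\eta\ell)^2$, where $\eta\in(0,1)$ is a small constant. Condition 3 holds.

To check condition 4, let $A$ be a lower set of a cell; upper sets are symmetric. Let $r=\lceil\eta\ell\rceil$, and use coordinates within the cell.

- If $(r,r)\notin A$, then $A$ lies in the union of two fixed disjoint rectangles, each of area at most $4\eta\ell^2$. By Lemma 11(i), these sets contribute at most $C\sqrt\eta\,\Lambda$.
- If $(r,r)\in A$, then $s|A|\ge w(Q)$. By the variance bound, these sets contribute at most $2\ell$.

So we may take $\gamma=C\sqrt\eta\,\Lambda+2\ell$. Fix $\eta$ so small that $16(\gamma+C_0\ell)\le w_0$ for all large $\ell$. Then choose
$$\ell=\big\lceil(8C_2\eta^{-2}m\log^{3/4}m)^{1/2}\big\rceil,$$
which ensures $2sk\le1$. Lemma 10 gives
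$$R^{\rm LS}\ge c(m/\ell)^2\log^{3/2}\ell\ge cm\log^{3/4}m .$$

**The block estimator.** This is any $\tilde f(x)$ between $\max_{u\preceq x}\min_{v\succeq x}\bar y_{[u,v]}$ and $\min_{v\succeq x}\max_{u\preceq x}\bar y_{[u,v]}$, where a bar denotes the average over a rectangle. Deng and Zhang [DZ, proof of Proposition 2] show that
$$\mathbb E\big(\max_{u\preceq x}\bar\xi_{[u,v]}\big)_+^2\le C/|[x,v]|.$$
Hence, for every $v\succeq x$,
$$\mathbb E(\tilde f(x)-f(x))_+^2\le2(f(v)-f(x))^2+C/|[x,v]|. \tag{11}$$

Let $a_1\le\dots\le a_L$ be the values of $f$ along one diagonal, and set $a_i=3$ for $i>L$. For $i\le L$, let $H_i$ be the least $h\ge1$ with $a_{i+h}-a_i>1/h$. Then $i+H_i-1\le L$. Taking $v$ to be the point with that index bounds (11) at the $i$th point by $C/H_i^2$.

Scan the intervals $[i,i+H_i)$ in increasing order of length, keeping each one that is disjoint from those already kept. The kept intervals satisfy $\sum_j1/H_j\le3$. Every $i$ has a kept index $j$ with $H_j\le H_i$ and $|i-j|<H_i$. Therefore
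$$\sum_iH_i^{-2}\le\sum_{j\text{ kept}}\sum_{i\in\mathbb Z}\max\{H_j,|i-j|\}^{-2}\le\sum_{j\text{ kept}}5/H_j\le15 .$$
Sum over the $2m-1$ diagonals and treat the negative part symmetrically. The total risk is at most $Cm$, which completes (a).

**Metric entropy.** The lower bound in (c) is in [GW]. For the upper bound, let $\varepsilon\le1$ and $m=\lceil32\varepsilon^{-2}\rceil$. Average each function over the cells of an $m\times m$ grid, obtaining an element of $K_1$ on $[m]^2$. The oscillations on the cells of a diagonal add up to at most $1$. So averaging moves a function by at most $\sqrt{2/m}\le\varepsilon/4$ in $L^2$.

An $\varepsilon$-separated set within $2\varepsilon$ of a member of the class thus becomes an $(m\varepsilon/2)$-separated subset of $K_1$ within $2m\varepsilon$ of a member of $K_1$. By Lemma 9 and (3), its log-cardinality is at most $C\varepsilon^{-2}$. Summing over the scales $\varepsilon,2\varepsilon,4\varepsilon,\dots$ proves (c). ∎

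## References

- [ALMT] D. Amelunxen, M. Lotz, M. McCoy, J. Tropp. Living on the edge: phase transitions in convex programs with random data. *Inf. Inference*, 2014.
- [C] Sourav Chatterjee. A new perspective on least squares under convex constraint. *Ann. Statist.*, 2014.
- [CGS] Sabyasachi Chatterjee, A. Guntuboyina, B. Sen. On matrix estimation under monotonicity constraints. *Bernoulli*, 2018. arXiv:1506.03430.
- [DZ] H. Deng, C.-H. Zhang. Isotonic regression in multi-dimensional spaces and graphs. *Ann. Statist.*, 2020. arXiv:1812.08944.
- [GW] F. Gao, J. Wellner. Entropy estimate for high-dimensional monotonic functions. *J. Multivariate Anal.*, 2007. arXiv:math/0512641.
- [H] Q. Han. Set structured global empirical risk minimizers are rate optimal in general dimensions. *Ann. Statist.*, 2021. arXiv:1905.12823.
- [HWCS] Q. Han, T. Wang, S. Chatterjee, R. Samworth. Isotonic regression in general dimensions. *Ann. Statist.*, 2019. arXiv:1708.09468.
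- [N1] M. Neykov. On the minimax rate of the Gaussian sequence model under bounded convex constraints. arXiv:2201.07329.
- [N2] M. Neykov. Polynomial-time near-optimal estimation over certain type-2 convex bodies. arXiv:2512.22714.
- [PS] A. Pananjady, R. Samworth. Isotonic regression with unknown permutations: statistics, computation, and adaptation. *Ann. Statist.*, 2022. arXiv:2009.02609.
- [RWD] T. Robertson, F. Wright, R. Dykstra. *Order Restricted Statistical Inference*. Wiley, 1988.
- [S] P. Shor. The average-case analysis of some on-line algorithms for bin packing. *Combinatorica*, 1986.
- [SWW] J. Spouge, H. Wan, W. Wilbur. Least squares isotonic regression in two dimensions. *J. Optim. Theory Appl.*, 2003.
- [T] M. Talagrand. *Upper and Lower Bounds for Stochastic Processes*. Springer, 2014.
- [W] S. Wang. The minimax rate of denoising flows on trees. arXiv:2609.14091.
- [Z] C.-H. Zhang. Risk bounds in isotonic regression. *Ann. Statist.*, 2002.
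- [Zi] M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. *ICML*, 2003.
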